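\documentclass[11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\iO}{\int_\Omega}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title{The anisotropic Cahn--Hilliard equation with degenerate mobility:\\[0.5ex]
Convergence to crystalline surface diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

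\begin{document}
\maketitle

\begin{abstract}
\noindent
We derive motion by crystalline surface diffusion, the evolution law for completely faceted crystals proposed by Carter, Roosen, Cahn and Taylor, as a sharp interface limit in the plane. The diffuse interface model is the anisotropic Cahn--Hilliard equation with mobility $1-\ph^2$ in the deep quench regime, with an anisotropy that becomes crystalline as the interface width tends to zero. All energy dissipating weak solutions with well-prepared data converge, at an algebraic rate, for as long as the limiting polygon stays nondegenerate. The polygon need not be convex, and neither energy convergence nor additional regularity is assumed. The main step is a rigidity estimate by which the dissipation keeps diffuse facets flat and diffuse corners sharp.
\end{abstract}

\section{Introduction}

If the mobility in the Cahn--Hilliard equation vanishes in the pure phases, mass can only travel inside the thin layer that separates them. The equation then serves as a phase field model for surface diffusion, the mechanism behind the reshaping of crystals and the dewetting of solid films. With an anisotropic energy, in the deep quench regime and on the slow time scale, it reads
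\begin{subequations}\label{Sys}
\begin{align}
 &\eps\,\partial_t\ph=\Div\big((1-\ph^2)\nabla\mu\big),\\
 &\mu=-\eps\Div\big(A_\eps'(\nabla\ph)\big)-\tfrac1\eps\ph,\label{Sys:mu}\\
 &\ph|_{t=0}=\ph_0 .
\end{align}
\end{subequations}
Here $\ph\in[-1,1]$ is the order parameter, $\eps>0$ measures the width of the layer, and $A_\eps=\frac12\gamma_\eps^2$ for a surface tension $\gamma_\eps$. The associated free energy is
\[
 E_\eps(\ph)=\iO \eps A_\eps(\nabla\ph)+\frac{1-\ph^2}{2\eps}.
\]

Weak solutions were constructed by Elliott and Garcke \cite{EG} for isotropic energies, and by Garcke, Knopf and Signori \cite{GKS} for strongly convex anisotropies of class $C^{1,1}$. The interest in these solutions comes from the limit $\eps\to0$. Cahn, Elliott and Novick-Cohen \cite{CEN} obtained surface diffusion in this limit by matched asymptotic expansions, and Taylor and Cahn \cite{TC} linked the anisotropic diffuse and sharp laws through their gradient flow structures. For smooth anisotropies, the expansions of \cite{RRV,GKNZ} lead to
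\begin{equation}\label{SD}
 V=\frac{\pi^2}{16}\,\partial_s\big(\gamma(\nu)\,\partial_s\kappa\big),
\end{equation}
stated here for curves and with the constant that belongs to \eqref{Sys}. In \eqref{SD}, $V$ is the outer normal velocity, $\nu$ the normal, $s$ the arclength and $\kappa$ the anisotropic curvature. These derivations are formal, and they are delicate: for some combinations of mobility and potential, bulk diffusion survives in the limit \cite{LMS}.

Many crystals are faceted. Their surface tension $\gamma$ is piecewise linear, or \emph{crystalline}, and their equilibrium shape is a polygon. The curvature is then a nonlocal quantity and \eqref{SD} is no longer a partial differential equation. Carter, Roosen, Cahn and Taylor \cite{CRCT} formulated it as a system of ordinary differential equations for the positions of the facets; see \cite{GG} for an analysis of graph-like curves. For the second order analogue, crystalline curvature flow, phase field approximations were justified in \cite{BGoN,GOS} by comparison principles, which fourth order equations lack. We know of no earlier rigorous derivation of crystalline surface diffusion from a diffuse interface model.

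This paper gives such a derivation in two dimensions. We let $\gamma_\eps$ run through the class of \cite{GKS} and tend to a crystalline $\gamma$, allowing the ellipticity constants to degenerate like powers of $\eps$. Theorem~\ref{THM} states that the solutions of \eqref{Sys} converge to the polygonal flow of \cite{CRCT}.

We measure the error by a relative energy. Such functionals were introduced for the Allen--Cahn equation by Fischer, Laux and Simon \cite{FLS}, adapted to smooth anisotropies by Laux, Stinson and Ullrich \cite{LSU}, and used for the stability of planar isotropic surface diffusion by Kroemer and Laux \cite{KL}. In the crystalline case the method meets an obstruction. Cutting off a corner over a length $\ell$ does not change the crystalline perimeter, and the relative energy $\cE$ notices the cut only at order $\ell^2$. The path of the flux, however, changes over the whole length $\ell$. A direct estimate therefore gives no more than $\dot\cE\le C\sqrt\cE$, which does not imply stability.

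We remove this obstruction by showing that a cut corner costs dissipation (Proposition~\ref{PROP:RIG}). The argument uses the stress tensor, as in \cite{LM}, but restricted to the set where the chemical potential is close to the crystalline curvature. This separates the main interface from small droplets, on which $\mu$ is out of control. It also needs an integral form of Modica's gradient bound \cite{Modica} that survives the crystalline limit (Lemma~\ref{LEM:MOD}); for related bounds see \cite{Chen,CFV}. Finally, we compare $\ph$ with a polygon whose facets are fitted to $\ph$ at each time, and show afterwards that this polygon almost follows the flow.

Section~2 contains the assumptions and the definition of the limit flow. The main result is stated in Section~3 and proved in Section~4. Two technical facts on weak solutions are collected in the Appendix.

\section{Preliminaries}

\subsection{Assumptions}
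\begin{enumerate}[label=(A\arabic*),topsep=0ex]
\item\label{A1} $\Omega$ is a two-dimensional flat torus and $T>0$.
\item\label{A2} The Wulff shape $W\subset\R^2$ is a compact convex polygon with nonempty interior and $W=-W$. The crystalline surface tension is $\gamma(p)=\max_{z\in W}z\cdot p$.
\item\label{A3} For $\eps\in(0,1)$, the function $\gamma_\eps\in C^2(\R^2\setminus\{0\})$ is a norm, and $A_\eps=\frac12\gamma_\eps^2$ satisfies
\[
 \eps^{1/2}I\le A_\eps''\le\eps^{-1/2}I\quad\text{on }\R^2\setminus\{0\}.
\]
The number $\sigma$ satisfies $\sigma\ge\eps^{1/12}$ and $|\gamma_\eps-\gamma|\le\sigma\gamma$.
\end{enumerate}
Every $\gamma$ as in \ref{A2} is a finite sum $\sum_l|b_l\cdot p|$. For small $\eps$, its usual regularization $\gamma_\eps(p)=\sum_l((b_l\cdot p)^2+\lambda^2|p|^2)^{1/2}$, cf.\ \cite{BGN}, satisfies \ref{A3} with $\lambda=\eps^{1/5}$ and $\sigma=\eps^{1/12}$.

\subsection{Notation}
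We write $q^\perp$ for the rotation of $q\in\R^2$ by $+\pi/2$, and $\nabla^\perp g=(\nabla g)^\perp$. Integrals without a domain are taken over $\Omega$, and those that contain $\nabla\mu$ over the set $O$ defined next. With a function $\ph:\Omega\to[-1,1]$ we associate
\[
 m=1-\ph^2,\quad O=\{m>0\},\quad p=-\nabla\ph,\quad
 u=\frac1{c_0}\int_{-1}^{\ph}\sqrt{1-y^2}\,dy,\quad c_0=\frac\pi2,
\]
and $G=1+\ph-2u$. Then $0\le u\le1$, $c_0\nabla u=-\sqrt m\,p$, and
\begin{equation}\label{Gm}
 |G|+u(1-u)\le Cm .
\end{equation}
The crystalline energy density and the discrepancy are
\[
 e=\frac\eps2\gamma(p)^2+\frac m{2\eps},\qquad
 \dd=\frac m{2\eps}-\frac\eps2\gamma_\eps(p)^2 .
\]
Both vanish a.e.\ outside $O$. The density of $E_\eps$ differs from $e$ by at most $C\sigma e$.

\subsection{Crystalline surface diffusion}
Let $P$ be a compact polygon inside a period cell of $\Omega$, bounded by a simple closed curve. Its edges $\Gamma_1,\dots,\Gamma_N$ are numbered counterclockwise modulo $N$. They have outer unit normals $\nu_i$ and tangents $\tau_i=\nu_i^\perp$, and $x_i$ is the corner between $\Gamma_i$ and $\Gamma_{i+1}$. We call $P$ \emph{admissible} if each $\nu_i$ is the outer normal of an edge $W_i$ of $W$, and if $W_i$ and $W_{i+1}$ share exactly one vertex $w_i$. We keep the normals fixed and write $P=P(h)$, where $h_i=\nu_i\cdot x_i$. Put
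\[
 \gamma_i=\gamma(\nu_i),\qquad \Lambda_i=(w_i-w_{i-1})\cdot\tau_i,\qquad
 \cP(h)=\sum_i\gamma_i|\Gamma_i| .
\]
If points $y_i$ satisfy $y_i-y_{i-1}\parallel\tau_i$ for all $i$, then $\gamma_i=w_i^\perp\cdot\tau_i$ and a summation by parts give
\begin{equation}\label{SBP}
 \sum_i\gamma_i(y_i-y_{i-1})\cdot\tau_i=\sum_i\Lambda_i\,\nu_i\cdot y_i .
\end{equation}
In particular, $\cP(h)=\sum_i\Lambda_ih_i$.

Let $Z(h)$ be the space of continuous functions $\zeta$ on $\partial P$ that are polynomials of degree at most two on each edge and whose flux $\gamma_i\zeta'$ is continuous at the corners. Primes denote arclength derivatives, and $\zeta''|_i$ is the constant value of $\zeta''$ on $\Gamma_i$. For $\zeta,\tilde\zeta\in Z(h)$,
\begin{equation}\label{GREEN}
 \sum_i\gamma_i\int_{\Gamma_i}\zeta'\tilde\zeta'=-\sum_i\gamma_i\,\zeta''|_i\int_{\Gamma_i}\tilde\zeta .
\end{equation}
Hence $\zeta\mapsto(\int_{\Gamma_i}\zeta)_i\in\R^N$ is injective, and it is bijective because $\dim Z(h)\ge3N-2N$. Let $\zeta_1,\dots,\zeta_N$ be the basis with $\int_{\Gamma_i}\zeta_k=\delta_{ik}$. The \emph{crystalline curvature} is $\kappa=\sum_k\Lambda_k\zeta_k$, and \emph{crystalline surface diffusion} \cite{CRCT} is the system
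\begin{equation}\label{ODE}
 \dot h_k=V_k(h):=\frac{\pi^2}{16}\,\gamma_k\,\kappa''|_k,\qquad k=1,\dots,N .
\end{equation}
Its right-hand side is smooth as long as all edges have positive length.

The \emph{Cahn--Hoffman field} is the continuous map $\xi:\partial P\to\R^2$ with $\xi(x_i)=w_i$ and $\xi'=\kappa\tau_i$ on $\Gamma_i$. We call an admissible polygon \emph{nondegenerate} if $\kappa(x_i)\ne0$ for all $i$, and if $\xi$ maps the relative interior of each $\Gamma_i$ into the relative interior of $W_i$. This is a strict form of the usual condition under which facets do not break, cf.\ \cite{CRCT,BNP}. It is an open condition on $h$. Thus every nondegenerate polygon generates a unique solution of \eqref{ODE}, which remains nondegenerate on a maximal time interval.

For example, a convex admissible polygon with $\kappa>0$ is nondegenerate. This includes all polygons near a dilate of $W$. For $W=[-1,1]^2$ and a rectangle with sides $a\ge b$, the tangential component of $\xi$ on a long side is $\lambda y^3+(1-\lambda)y$, where $y\in[-1,1]$ and $\lambda=\frac{a(a-b)}{2b(a+b)}$. On a short side, $a$ and $b$ are interchanged. The rectangle is nondegenerate precisely if $\lambda<4$, that is, $a/b<\frac12(9+\sqrt{113})\approx9.8$. Under \eqref{ODE}, $ab$ is constant and $\dot b=3\pi^2(a-b)/(a^2b(a+b))$, so it then stays nondegenerate for all times.

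\subsection{Weak solutions}
As in \cite{GKS}, a \emph{weak solution} of \eqref{Sys} is a pair $(\ph,J)$ with $|\ph|\le1$, $J\in L^2(0,T;L^2(\Omega;\R^2))$,
\[
 \ph\in H^1(0,T;H^1(\Omega)^*)\cap C^0([0,T];L^2(\Omega))\cap L^\infty(0,T;H^1(\Omega))\cap L^2(0,T;H^2(\Omega)),
\]
and $\ph(0)=\ph_0$, such that, with $\mu$ defined by \eqref{Sys:mu},
\begin{equation}\label{WF}
 \langle\partial_t\ph,\zeta\rangle=\int J\cdot\nabla\zeta,\qquad
 \eps\int J\cdot Y=\int\mu\Div(mY)
\end{equation}
for a.e.\ $t$, all $\zeta\in H^1(\Omega)$ and all $Y\in H^1(\Omega;\R^2)\cap L^\infty(\Omega;\R^2)$. We call it \emph{dissipative} if
\begin{equation}\label{EI}
 E_\eps(\ph(t))+\int_0^t\cD\le E_\eps(\ph_0)\quad\text{for all }t\in[0,T],\qquad \cD=\eps\int\frac{|J|^2}m ,
\end{equation}
where $\cD=\infty$ unless $J=0$ a.e.\ on $\{m=0\}$. The solutions constructed in \cite{GKS} are dissipative, see Lemma~\ref{LEM:EI}. Hence such solutions exist for every $\ph_0\in H^1(\Omega)$ with $|\ph_0|\le1$.

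For a.e.\ $t$, the function $\ph(t)\in H^2(\Omega)$ is continuous, so that $O$ is open. Choosing $Y=Y_0/m$ with $Y_0\in C_c^\infty(O;\R^2)$ in \eqref{WF}, we find
\begin{equation}\label{FLUX}
 \mu\in L^2(\Omega)\cap H^1_{\rm loc}(O),\qquad J=-\frac m\eps\nabla\mu\ \text{ in }O,\qquad \cD=\frac1\eps\int m|\nabla\mu|^2<\infty .
\end{equation}

\section{Main result}

\begin{theorem}\label{THM}
Assume \ref{A1} and \ref{A2}, and let $\bar h:[0,T]\to\R^N$ be a solution of \eqref{ODE} such that $\bar P(t)=P(\bar h(t))$ is nondegenerate for all $t\in[0,T]$. There are constants $C,\sigma_0>0$, depending only on $\Omega$, $W$, $T$ and $\bar P$, with the following property. Let \ref{A3} hold with $\sigma\le\sigma_0$, and let $\ph_0\in H^1(\Omega)$ satisfy $|\ph_0|\le1$ and
\begin{equation}\label{INI}
 \Big\|\frac{1+\ph_0}2-\one_{\bar P(0)}\Big\|_{L^1(\Omega)}\le\sqrt\sigma,\qquad
 E_\eps(\ph_0)\le\frac\pi2\,\cP(\bar h(0))+\sqrt\sigma .
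\end{equation}
Then every dissipative weak solution of \eqref{Sys} satisfies, for all $t\in[0,T]$,
\[
 \Big\|\frac{1+\ph(t)}2-\one_{\bar P(t)}\Big\|_{L^1(\Omega)}
 +\Big|E_\eps(\ph(t))-\frac\pi2\,\cP(\bar h(t))\Big|\le C\sigma^{1/4}.
\]
\end{theorem}

In particular, if $\gamma_\eps\to\gamma$ and the initial data converge in $L^1$ and in energy, then the whole family of solutions converges to the crystalline flow, uniformly on $[0,T]$. No uniqueness for \eqref{Sys} is needed. Data satisfying \eqref{INI} exist: with the coordinate $n$ of Section~\ref{SEC:COORD}, take $\ph_0=-\sin(n/\eps)$ for $|n|\le\pi\eps/2$, and $\ph_0=2\cdot\one_{\bar P(0)}-1$ elsewhere.

The theorem does not cover the evolution after a facet has vanished or broken, nor three space dimensions. It also leaves open the diffuse model with $\gamma_\eps=\gamma$, which lies outside the theory of \cite{GKS}. Apart from existence, the bounds on $A_\eps''$ are used only through Lemma~\ref{LEM:MOD}. We have not optimized the exponents.

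\section{Convergence to crystalline surface diffusion}

We fix a compact neighborhood $\mathcal K\subset\R^N$ of $\bar h([0,T])$ that consists of nondegenerate polygons. The letters $C$ and $c$, and the constants in $O(\cdot)$, depend only on the data listed in Theorem~\ref{THM} and on $\mathcal K$. In Sections~\ref{SEC:COORD}--\ref{SEC:FLUX} the time is frozen: $h\in\mathcal K$ is given, $P=P(h)$, and $\ph\in H^1(\Omega)$ satisfies $|\ph|\le1$ and $E_\eps(\ph)\le c_0\cP(\bar h(0))+1$. In particular, $\int m\le C\eps$. From Section~\ref{SEC:MOD} on, we also assume $\ph\in H^2(\Omega)$ and \eqref{FLUX}. All integrations by parts on $O$ are justified by Lemma~\ref{LEM:IBP}.

\subsection{Adapted coordinates and relative energy}\label{SEC:COORD}

Let $x(s)$ parametrize $\partial P$ by arclength, and let $\rho(s)$ be the arclength distance to the nearest corner. We write $\nu=\nu_i$ and $\tau=\tau_i$ if $x(s)\in\Gamma_i$. The map
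\[
 X(s,n)=x(s)+n\,\xi(s)
\]
has $\partial_sX=(1+n\kappa)\tau$, $\partial_nX=\xi$ and Jacobian $\gamma_i(1+n\kappa)$. For fixed small $n$ it parametrizes the boundary of the polygon with heights $h_i+n\gamma_i$. Hence, for a small $\delta>0$ independent of $h$, it maps $\{|n|<\delta\}$ onto a neighborhood $U$ of $\partial P$ in a bi-Lipschitz way, and $\frac12\le1+n\kappa\le2$. We regard $s$, $n$, $\xi$, $\kappa$ and $\rho$ as functions on $U$, and put $|n|=\delta$ outside $U$. In $U$ we have $P=\{n\le0\}$ and
\[
 \nabla n=\frac{\nu_i}{\gamma_i},\qquad \Div\xi=\frac\kappa{1+n\kappa},\qquad
 c_0\partial_nu=-\sqrt m\,\xi\cdot p,\qquad c_0\partial_su=-(1+n\kappa)\sqrt m\,\tau\cdot p .
\]
Fix a smooth cut-off $\eta(n)\in[0,1]$ that equals $1$ for $|n|\le\delta/2$ and has support in $\{|n|<\delta\}$. We extend $\zeta\in Z(h)$ to $\Omega$ by
\[
 \hat\zeta=\eta(n)\Big[\zeta(s)+\zeta'(s)\,(\xi\cdot\tau)\max\{-\rho,\min\{n,\rho\}\}\Big].
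\]
The second term vanishes where $\rho=0$. Thus $\hat\zeta_k$ and $\hat\kappa=\sum_k\Lambda_k\hat\zeta_k$ are Lipschitz continuous, jointly in $x$ and $h$. Comparing the derivatives in $s$ and $n$, we obtain in $U$, for $\zeta=\zeta_k$ or $\kappa$,
\begin{equation}\label{EXT}
 |\hat\zeta-\zeta(s)|\le C|n|,\qquad |\nabla\hat\zeta-\zeta'(s)\tau|\le C|n|+C\one_{\{\rho<|n|\}} .
\end{equation}

With the Lipschitz field $\Xi=(1-n^2/\delta^2)\xi$, extended by zero, the relative energy density is
\[
 f=e+c_0\,\Xi\cdot\nabla u=\frac1{2\eps}\big(\eps\gamma(p)-\sqrt m\big)^2+\sqrt m\,\big(\gamma(p)-\Xi\cdot p\big)\ge0 .
\]
We set
\[
 \cE=\int f+\sqrt\sigma,\qquad \cN=\|u-\one_P\|_{L^1(\Omega)},\qquad j=E_\eps(\ph)-c_0\cP(h).
\]
Note that $\eps^{1/12}\le\sigma\le\cE^2$. In particular, $\eps$ and $\sigma$ are small whenever $\cE$ is.

Since $\xi\in W=-W$, we have $|\xi\cdot p|\le\gamma(p)$. This gives $f\le2e$, $|\nabla u|\le Ce$, and
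\begin{equation}\label{PW1}
 n^2e\le Cf\ \text{ in }\Omega,\qquad
 \frac1\eps\big(\eps\gamma(p)-\sqrt m\big)^2+\sqrt m\,\big(\gamma(p)-\xi\cdot p\big)\le Cf\ \text{ in }U .
\end{equation}
Consequently, in $U$,
\begin{equation}\label{PW2}
 0\le e+c_0\partial_nu\le Cf,\qquad \Big|\frac m\eps+c_0\partial_nu\Big|\le C\sqrt{ef}.
\end{equation}
Nondegeneracy implies $\xi\pm c\rho\tau\in W$. Moreover, on each half of an edge there is a constant sign $\varsigma$ with $\xi+c\varsigma\tau\in W$. Therefore
\begin{equation}\label{PW3}
 c\rho|\tau\cdot p|\le\gamma(p)-|\xi\cdot p|,\qquad \rho|\partial_su|\le Cf,\qquad
 |\partial_su|\le\varsigma\,\partial_su+Cf .
\end{equation}
The weight $\rho$ reflects the loss of coercivity at the corners. We will use it together with the following inequality. If $g$ is absolutely continuous on $\Gamma_i$ and $s_i$ lies in the middle third of $\Gamma_i$, then, by Fubini's theorem,
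\begin{equation}\label{HARDY}
 \int_{\Gamma_i}|g-g(s_i)|\,ds\le2\int_{\Gamma_i}\rho|g'|\,ds .
\end{equation}
Finally, put $\beta(s)=\int_{-\delta}^\delta f\,dn$. Then $\int\beta\,ds\le C\cE$, and by \eqref{PW2},
\begin{equation}\label{LINE}
 \int_{-\delta}^\delta(\partial_nu)^+\,dn\le C\beta(s),\qquad \int_{-\delta}^\delta e\,dn\le c_0+C\beta(s).
\end{equation}

We say that $P(h)$ is \emph{fitted} to $\ph$ if
\begin{equation}\label{FIT}
 \int\Big(\frac{1+\ph}2-\one_{P(h)}\Big)\hat\zeta_k=0,\qquad k=1,\dots,N .
\end{equation}

\begin{lemma}\label{LEM:COER}
There is $\delta_0>0$ such that, if \eqref{FIT} holds and $\cN,j,\sigma\le\delta_0$, then
\begin{equation}\label{COER}
 \cN\le C\cE,\qquad \tfrac12\cE\le j+\sqrt\sigma\le2\cE .
\end{equation}
\end{lemma}

\begin{proof}
Let $\cB=\sigma+\int|n||u-\one_P|$. We have $\int_P\Div\Xi=\cP(h)$ and $|\Div\Xi-\hat\kappa|\le C|n|$. By \eqref{Gm} and \eqref{FIT}, $\int(u-\one_P)\hat\kappa=O(\eps)$. Hence
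\begin{equation}\label{Ej}
 \int f=\int e-c_0\cP(h)-c_0\int(u-\one_P)\Div\Xi=j+O(\cB).
\end{equation}
In particular, $\cE$ is small if $\delta_0$ is.

For $\delta'\in(0,\delta)$, multiply $u-\one_P$ by a Lipschitz cut-off that vanishes for $|n|\le\delta'/2$ and equals $1$ for $|n|\ge\delta'$. By \eqref{PW1}, the product has $W^{1,1}$-norm at most $C_{\delta'}(\cE+\cN)$. We use $W^{1,1}(\Omega)\subset L^2(\Omega)$ and the identity $|u-\one_P|=|u-\one_P|^2+u(1-u)$ to get
\[
 \cB\le\delta'\cN+C_{\delta'}(\cE+\cN)^2 .
\]
Thus, for any $\vartheta>0$, we have $\cB\le\vartheta(\cE+\cN)$ once $\delta_0$ is small enough.

Let $H(s)=\int_{-\delta}^\delta(u-\one_P)\,dn$, and let $H_i$ be its value at the midpoint of $\Gamma_i$. By \eqref{PW3} and \eqref{HARDY}, $\int_{\Gamma_i}|H-H_i|\,ds\le C\cE$. Now \eqref{FIT} and \eqref{EXT} give
\[
 0=\sum_i\gamma_i\int_{\Gamma_i}H\zeta_k\,ds+O(\cB)=\gamma_kH_k+O(\cE+\cB),
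\]
so that $\int|H|\,ds\le C(\cE+\cB)$. On each line,
\[
 \int_{-\delta}^\delta|u-\one_P|\,dn=|H(s)|+2\min\Big\{\int_0^\delta u\,dn,\int_{-\delta}^0(1-u)\,dn\Big\}.
\]
If $\beta(s)$ is small, \eqref{LINE} shows that $u\le\frac34$ on $(0,\delta)$ or $u\ge\frac14$ on $(-\delta,0)$. By \eqref{Gm}, the minimum is then at most $C\int m\,dn$. Otherwise it is at most $C\beta(s)$. Hence $\cN\le C(\cE+\cB)$. Choosing $\vartheta$ small and recalling \eqref{Ej}, we obtain \eqref{COER}.
\end{proof}

In Sections~\ref{SEC:RIG} and~\ref{SEC:FLUX} we assume that $\cN\le C\cE$ and $\cE\le1$.

\subsection{A uniform bound on the discrepancy}\label{SEC:MOD}

For the optimal profile one has $\eps\gamma_\eps(p)=\sqrt m$. The next lemma shows that the gradient is essentially never steeper than this, except where $\mu$ is very large.

\begin{lemma}\label{LEM:MOD}
Suppose that $\cD\le C$, and let $S=\{x\in O:|\mu|\le\eps^{-7/8}\}$. Then, for small $\sigma$,
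\[
 \int_O\frac{\eps e^2}m\le C\eps^{-1/2},\qquad
 \int_S\dd^-+\int_{S\cap\{\eps\gamma_\eps(p)>2\sqrt m\}}\frac{\eps e^2}m\le C\sigma .
\]
\end{lemma}

\begin{proof}
In this proof we use the variable $y=x/\eps$, on a torus of area $C\eps^{-2}$, and $\|\cdot\|$ is the $L^2$-norm. Let $K=\eps^{-1/2}$, $\lambda=\eps^{1/8}$, $v=\arcsin\ph$ on $O$, and $\tilde\mu=\eps\mu=-\Div A_\eps'(\nabla\ph)-\ph$. Our assumptions become
\[
 \|\nabla\ph\|^2+\int m\le C\eps^{-1},\qquad \|\sqrt m\,\nabla\tilde\mu\|\le C\eps^{3/2}.
\]
Strong convexity gives $\int\Div A_\eps'(\nabla\ph)\,\Delta\ph\ge K^{-1}\|D^2\ph\|^2$, as in \cite[Section~4.2]{GKS}. By Lemma~\ref{LEM:IBP}, $\|\nabla v\|\le C\eps^{-1/2}\|D^2\ph\|^{1/2}$. Testing $\tilde\mu$ with $-\Delta\ph$, we therefore find
\[
 K^{-1}\|D^2\ph\|^2\le\|\nabla\ph\|^2+\int_O\sqrt m\,\nabla\tilde\mu\cdot\nabla v\le C\eps^{-1}+C\eps\|D^2\ph\|^{1/2}.
\]
Since $\sqrt m\,|D^2v|\le|D^2\ph|+|\nabla v|^2$, it follows that
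\begin{equation}\label{H2}
 \|D^2\ph\|^2+\int_O|\nabla v|^4+\int_Om|D^2v|^2\le CK\eps^{-1}.
\end{equation}
Write $g=\gamma_\eps(\nabla v)$. In the new variable, $\eps e^2m^{-1}dx$ is comparable to $\eps m(1+g^2)^2dy$, and $\dd^-dx=\frac\eps2m(g^2-1)^+dy$. Thus \eqref{H2} proves the first claim.

Let $\Upsilon=A_\eps'(\nabla v)$. On $O$, the definition of $\tilde\mu$ reads
\begin{equation}\label{EQV}
 \Div\Upsilon=(g^2-1)\tan v-\frac{\tilde\mu}{\cos v}.
\end{equation}
Choose a smooth nondecreasing function $F$ with $F(g)=0$ for $g^2\le1+3\lambda$ and $F(g)=1$ for $g^2\ge1+4\lambda$, and put $Y=F(g)\gamma_\eps'(\nabla v)$. The field $Y$ is bounded, and it is the gradient of a convex function evaluated at $\nabla v$. Hence $DY=MD^2v$ with $M$ symmetric and positive semidefinite, and
\[
 \tr(D\Upsilon\,DY)=\tr\big(A_\eps''\,D^2v\,M\,D^2v\big)\ge0 .
\]
Let $\chi\in[0,1]$ be a function of $\tilde\mu$ with Lipschitz constant $1/\lambda$ that equals $1$ for $|\tilde\mu|\le\lambda$ and $0$ for $|\tilde\mu|\ge2\lambda$. We integrate the divergence of $\chi m\,(Y\cdot\nabla)\Upsilon$ over $O$ and obtain
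\[
 0=\int_O\chi m\tr(D\Upsilon\,DY)+(Y\cdot\nabla)\Upsilon\cdot\nabla(\chi m)+\chi m\,Y\cdot\nabla\Div\Upsilon .
\]
Because $A_\eps''(q)q=A_\eps'(q)$, we have $(Y\cdot\nabla)\Upsilon\cdot\nabla v=\frac12Y\cdot\nabla g^2$. Together with $m=\cos^2v$, $Y\cdot\nabla v=Fg$ and \eqref{EQV}, this yields
\begin{align*}
 (Y\cdot\nabla)\Upsilon\cdot\nabla m&=-\sin v\cos v\;Y\cdot\nabla g^2,\\
 m\,Y\cdot\nabla\Div\Upsilon&=\sin v\cos v\;Y\cdot\nabla g^2+Fg\,(g^2-1-\tilde\mu\ph)-\sqrt m\,Y\cdot\nabla\tilde\mu .
\end{align*}
The terms with $\nabla g^2$ cancel. Using $|D\Upsilon|\le K|D^2v|$ and \eqref{H2}, we arrive at
\begin{align*}
 \int_O\chi Fg\,(g^2-1-2\lambda)
 &\le C\int_O\sqrt m\,|\nabla\tilde\mu|+\frac{CK}\lambda\int_Om|D^2v||\nabla\tilde\mu|\\
 &\le C\eps^{1/2}+\frac{CK^{3/2}\eps}\lambda\le C\eps^{1/8}.
\end{align*}
The integrand on the left is nonnegative, and $S=\{|\tilde\mu|\le\lambda\}$. Therefore
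\[
 \int_{S\cap\{g^2\ge1+4\lambda\}}g\,(g^2-1)\le C\eps^{1/8}.
\]
This implies $\eps\int_Sm(g^2-1)^+\le C\eps^{1/8}$. The Gagliardo--Nirenberg inequality and \eqref{H2} give $\int|\nabla\ph|^6\le C\|D^2\ph\|^2\int|\nabla\ph|^4\le C\eps^{-3}$. Since $mg^2\le C|\nabla\ph|^2$, we conclude that
\[
 \eps\int_{S\cap\{g>2\}}mg^4\le C\eps\Big(\int|\nabla\ph|^6\Big)^{1/3}\Big(\int_{S\cap\{g>2\}}g^3\Big)^{2/3}\le C\eps^{1/12}.\qedhere
\]
\end{proof}

\subsection{Rigidity of facets and corners}\label{SEC:RIG}

We introduce the error in the chemical potential and the relative dissipation,
\[
 \omega=\mu-\frac{c_0}2\hat\kappa,\qquad \cR=\frac1\eps\int m|\nabla\omega|^2 .
\]
Note that $\cD\le2\cR+C$. By \eqref{PW1} alone, the energy at distance more than $r$ from the polygon is at most $C\cE/r^2$. The dissipation gives a much stronger bound.

\begin{proposition}\label{PROP:RIG}
There are $\cR_0,C_1>0$ such that, if $\cR+\cE\le\cR_0$ and $r=C_1\cE$, then
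\[
 \int_{\{|n|>2r\}}e+\int|\dd|\le C\big(\cE+\sqrt{\cR\cE}\big).
\]
\end{proposition}

\begin{proof}
Let $\alpha\in(0,1)$ be a small number, to be fixed in Step~4. Constants that depend on $\alpha$ are denoted by $C_\alpha$, and $\cR_0$ is chosen small in terms of $\alpha$.

We first record two facts on the lines $s=\text{const}$. For $0<r\le\delta/2$, call $s$ \emph{$r$-regular} if there is an interval $I_s\subset(-r,r)$ on which $\sigma\le u\le1-\sigma$, with $u=1-\sigma$ at its left end and $u=\sigma$ at its right end. If there is none, then $u>\sigma$ on $(0,r)$ or $u<1-\sigma$ on $(-r,0)$. By \eqref{Gm}, this forces $r\le C\int(|u-\one_P|+m/\sigma)\,dn$. Hence
\begin{equation}\label{REG}
 \big|\{s\text{ not $r$-regular}\}\big|\le\frac{C\cE}r,\qquad
 \int_{(-\delta,\delta)\setminus I_s}e\,dn\le C(\beta(s)+\sigma)\quad\text{for $r$-regular }s .
\end{equation}
The second bound follows from \eqref{PW2}, since the integral of $-\partial_nu$ outside $I_s$ is at most $2\sigma$.

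Next, let $\varrho\in H^1_{\rm loc}(O)$ be bounded, with $\sqrt m\,\nabla\varrho\in L^2(O)$ and $\varrho=0$ outside the support of $\eta$. We have $\int\nabla(\varrho\,\vartheta(s))\cdot\nabla^\perp u=0$ for all Lipschitz functions $\vartheta$. In the coordinates $(s,n)$ this shows that $N_\varrho(s)=-\int\varrho\,\partial_nu\,dn$ is absolutely continuous on $\partial P$, with
\begin{equation}\label{JAC}
 |N_\varrho'(s)|\le\int\big|\partial_s\varrho\,\partial_nu-\partial_n\varrho\,\partial_su\big|\,dn .
\end{equation}

\medskip\noindent\textbf{Step 1: $\omega$ is almost constant on most of the layer.}
We claim that there is $\omega_*\in\R$ with
\begin{equation}\label{CLASS}
 \int_{\{|\omega-\omega_*|>\alpha\}}e\le\frac{C\cE}\alpha .
\end{equation}
On $I_s$ we have $m\ge c\sigma$, and $\int m|\nabla\omega|\le C\eps$. Thus the oscillation of $\omega$ on $I_s$ is at most $\sigma$, except for a set of $s$ of measure at most $C\eps/\sigma^2\le C\cE$. Call $s$ \emph{good} if it is $\delta/2$-regular and not in this set. The other $s$ have measure at most $C\cE$. For good $s$, let $\omega_s$ be a value of $\omega$ on $I_s$.

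Pick a good $s_*$ with $\beta(s_*)\le C\cE$. Set $\omega_*=\omega_{s_*}$, $F(y)=\min\{|y-\omega_*|,1\}$ and $\varrho=\eta F(\omega)$. By \eqref{LINE} and \eqref{REG},
\[
 |N_\varrho(s)-F(\omega_s)|\le C(\beta(s)+\sigma)\quad\text{for good }s.
\]
By \eqref{JAC}, the oscillation of $N_\varrho$ is at most $C\int|\nabla\omega||\nabla u|+C\cE\le C(\sqrt\cR+\cE)$. Hence $F(\omega_s)\le C(\sqrt\cR+\cE+\beta(s))$ for good $s$. If $\cR_0$ is small, it follows that $|\omega-\omega_*|\le\alpha$ on $I_s$ for all good $s$ with $\beta(s)\le c\alpha$. The remaining $s$ have measure at most $C\cE/\alpha$. Now \eqref{CLASS} follows from \eqref{LINE}, \eqref{REG} and $e=f$ outside $U$.

\medskip\noindent\textbf{Step 2: A localized stress identity.}
Put $z=\gamma_\eps'(p)$, with $z=0$ where $p=0$. For Lipschitz fields $B$, let
\[
 \mathsf T[B]=\dd\Div B+\eps\gamma_\eps(p)\big[\gamma_\eps(p)\Div B-p\cdot(z\cdot\nabla)B\big].
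\]
This is the stress tensor of $E_\eps$ contracted with $\nabla B$. The divergence of the stress tensor is $\mu\nabla\ph$, and so
\begin{equation}\label{STRESS}
 \int\mathsf T[B]=\int\mu\,B\cdot p .
\end{equation}
Let $\chi\in[0,1]$ be a function of $\omega$ with Lipschitz constant $1/\alpha$ that equals $1$ for $|\omega-\omega_*|\le\alpha$ and $0$ for $|\omega-\omega_*|\ge2\alpha$. Put $\iota=\int_Oe|\nabla\chi|$. Using $\chi B$ in place of $B$, we get
\[
 \int\chi\,\mathsf T[B]=\int\chi\mu\,B\cdot p+O(\|B\|_\infty\,\iota).
\]
We insert $p=-2\nabla u-\nabla G$ on the right. By \eqref{Gm}, the term $\int G\Div(\chi\mu B)$ is bounded by $C_\alpha\eps(1+|\omega_*|)\|B\|_{W^{1,\infty}}$.

Now choose $B=\theta(n)(1+n\kappa)\xi$, where $\theta$ is Lipschitz with support in that of $\eta$. The decomposition $z=(z\cdot\nabla n)\xi+(z\cdot\nabla s)(1+n\kappa)\tau$ and $z\cdot p=\gamma_\eps(p)$ give
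\[
 \mathsf q:=\gamma_\eps(p)-(\xi\cdot p)(z\cdot\nabla n)=(1+n\kappa)(z\cdot\nabla s)(\tau\cdot p).
\]
Moreover,
\begin{align*}
 \Div B&=\theta'(1+n\kappa)+2\theta\kappa,\\
 p\cdot(z\cdot\nabla)B&=\big(\theta'(1+n\kappa)+\theta\kappa\big)\big(\gamma_\eps(p)-\mathsf q\big)+\theta\kappa\,\mathsf q+\theta n\kappa'(z\cdot\nabla s)(\xi\cdot p).
\end{align*}
With $\mathsf Q=\dd+\eps\gamma_\eps(p)\mathsf q$ and $2\dd+\eps\gamma_\eps(p)^2=m/\eps$, this yields
\[
 \mathsf T[B]=\theta'(1+n\kappa)\mathsf Q+\theta\kappa\frac m\eps+O(|n\theta|e).
\]
On the other side, $\mu=\frac{c_0}2\kappa+\omega+O(|n|)$. By \eqref{PW1} and \eqref{PW2}, the two terms containing $\theta\kappa$ cancel up to $C|\theta|\sqrt{ef}$. We obtain
\begin{multline}\label{STAR}
 \Big|\int\chi\theta'(1+n\kappa)\mathsf Q+2\int\chi\theta\,\omega\,(1+n\kappa)\partial_nu\Big|\\
 \le C\int\chi|\theta|\sqrt{ef}+C\|\theta\|_\infty\,\iota+C_\alpha\eps(1+|\omega_*|)\|\theta\|_{W^{1,\infty}} .
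\end{multline}

\medskip\noindent\textbf{Step 3: The constant $\omega_*$ is small.}
Take $\theta=\eta$ in \eqref{STAR}. The first integral is $O(\cE)$, because $|\mathsf Q|\le Ce$ and $\eta'=0$ for $|n|\le\delta/2$. By \eqref{REG}, most lines contain a full transition, so $\int e\ge c$. Together with \eqref{PW2} and \eqref{CLASS}, this gives $-\int\chi\eta(1+n\kappa)\partial_nu\ge c$. Therefore
\begin{equation}\label{OMS}
 |\omega_*|\le C(\alpha+\sqrt\cE+\iota).
\end{equation}
By the Cauchy--Schwarz inequality,
\[
 \iota\le\frac{\sqrt\cR}\alpha\Big(\int_{\{\alpha<|\omega-\omega_*|<2\alpha\}}\frac{\eps e^2}m\Big)^{1/2}.
\]
The first bound of Lemma~\ref{LEM:MOD} gives $|\omega_*|\le C_\alpha\eps^{-1/4}$. Hence $\{\chi>0\}\subset S$, and we may use the second bound. As $\eps e^2/m\le Ce$ where $\eps\gamma_\eps(p)\le2\sqrt m$, we infer from \eqref{CLASS} and then from \eqref{OMS} that
\begin{equation}\label{IOTA}
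 \iota\le C_\alpha\sqrt{\cR\cE},\qquad \int\chi\,\dd^-\le C\sigma,\qquad |\omega|\le C\alpha\ \text{ on }\{\chi>0\}.
\end{equation}

\medskip\noindent\textbf{Step 4: Conclusion.}
By \eqref{REG}, we can fix $C_1\ge1$, independently of $\alpha$, so that for $r=C_1\cE$ the middle third of every edge $\Gamma_i$ contains an $r$-regular point $s_i$ with $\beta(s_i)\le C\cE$. Let $\theta_1(n)$ be the odd function that is $0$ on $[0,r]$, affine on $[r,2r]$, and $1$ on $[2r,\infty)$. We want to bound
\[
 \cM=\int\chi|\theta_1|\eta\,e .
\]

Since $|z\cdot\nabla n|\le\gamma_\eps(\nabla n)\le1+\sigma$, we get from \eqref{PW3} that $\mathsf q\ge c\rho|\tau\cdot p|-C\sigma|p|$. Also $|\sqrt m-\eps\gamma_\eps(p)|\,|p|\le C|\dd|$. Hence
\[
 \mathsf Q\ge c\big(|\dd|+\rho|\partial_su|\big)-C\dd^--C\sigma e .
\]
We apply \eqref{STAR} with $\theta=(\theta_1+n)\eta$. Here $|\theta|\le C(|\theta_1|\eta+r)$ and $|\theta'|\le C/r$, and the region $\{|n|\ge\delta/2\}$ contributes $O(\cE)$. Using \eqref{IOTA} and $\sigma/r\le\cE$, we find
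\begin{equation}\label{CROSS}
 \int_{\{|n|<\delta/2\}}\chi(\theta_1'+1)\big(|\dd|+\rho|\partial_su|\big)
 \le C\alpha\cM+C\sqrt{\cE\cM}+C_\alpha\big(\cE+\sqrt{\cR\cE}\big).
\end{equation}
Now let $\varrho=\chi|\theta_1|\eta$. It vanishes on $I_{s_i}$, so $|N_\varrho(s_i)|\le C\cE$ by \eqref{REG}. From \eqref{PW2}, \eqref{HARDY} and \eqref{JAC} we deduce
\[
 \cM\le C\int|N_\varrho|\,ds+C\cE\le C\int\rho|N_\varrho'|\,ds+C\cE
 \le C\int\chi\theta_1'\,\rho|\partial_su|+C\iota+C\cE .
\]
We insert \eqref{CROSS} and fix $\alpha$ so small that the term $C\alpha\cM$ can be absorbed. This gives $\cM\le C(\cE+\sqrt{\cR\cE})$. The proposition follows from this bound, \eqref{CROSS}, \eqref{CLASS} and \eqref{PW1}.
\end{proof}

\subsection{Identification of the flux}\label{SEC:FLUX}

The misalignment between the layer and the polygon is measured, now without the weight $\rho$, by
\[
 \cT=\cE+\int_U|\partial_su|+\int|n|\,e+\int_{U\cap\{\rho<|n|\}}e+\int|\dd| .
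\]

\begin{lemma}\label{LEM:T}
It holds that $\cT\le C(\cE+\cR^{2/3}\cE^{1/3})$.
\end{lemma}

\begin{proof}
Let $r>0$. We integrate the last inequality in \eqref{PW3} over each half edge and over $|n|<\min\{r,\delta\}$. Since $0\le u\le1$, this gives $\int_{U\cap\{|n|<r\}}|\partial_su|\le C(r+\cE)$. By \eqref{LINE}, the energy in $U\cap\{\rho<r\}$ obeys the same bound. Hence
\[
 \cT\le C\Big(r+\cE+\int_{\{|n|>r\}}e+\int|\dd|\Big).
\]
If $\cR+\cE\le\cR_0$, we choose $r=2C_1\cE$, and Proposition~\ref{PROP:RIG} yields $\cT\le C(\cE+\sqrt{\cR\cE})$. Otherwise we choose $r=\cE^{1/3}$ and use \eqref{PW1} and $|\dd|\le C\sqrt{ef}+C\sigma e$. This gives $\cT\le C\cE^{1/3}\le C(\cR+\cE)^{2/3}\cE^{1/3}$.
\end{proof}

\begin{proposition}\label{PROP:FLUX}
For $k=1,\dots,N$,
\begin{align}
 \Big|\frac1\eps\int m\nabla\hat\kappa\cdot\nabla\hat\zeta_k+c_0\gamma_k\,\kappa''|_k\Big|&\le C\sqrt{\cE+\cR},\label{F1}\\
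 \Big|\frac1\eps\int m\nabla\omega\cdot\nabla\hat\zeta_k\Big|&\le C\big(\cE+\cR^{5/6}\cE^{1/6}\big).\label{F2}
\end{align}
\end{proposition}

\begin{proof}
Write $\zeta=\zeta_k$ and $b_i=\gamma_i\zeta''|_i$. By \eqref{GREEN}, $\sum_i\Lambda_ib_i=\gamma_k\kappa''|_k$. The flux $\gamma_i\zeta'$ is continuous on $\partial P$ and affine on each edge. Near every point of $\partial P$, corners included, it is thus the restriction of an affine function on $\R^2$. A partition of unity provides an extension $a\in C^\infty(\Omega)$ with $\|a\|_{C^3}\le C$. The field $B=-\nabla^\perp a$ is divergence free, and $B\cdot\nu_i=b_i$ on $\Gamma_i$. In $U$ we have
\begin{equation}\label{aB}
 |a-\gamma_i\zeta'(s)|+\big|(\tau\cdot\nabla)(B\cdot\nu)\big|\le C|n| .
\end{equation}

We first compare the two fluxes $\frac m\eps\nabla\hat\zeta$ and $-c_0a\nabla^\perp u$. We claim that
\begin{equation}\label{MIS}
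 \frac m\eps\nabla\hat\zeta=-c_0\,a\nabla^\perp u+\sqrt m\,\mathsf r,\qquad \eps\int|\mathsf r|^2\le C\cT .
\end{equation}
Here $\mathsf r=\frac{\sqrt m}\eps\nabla\hat\zeta-ap^\perp$. By \eqref{EXT} and \eqref{aB}, it suffices to estimate $\eps|p-\frac{\sqrt m}\eps\nabla n|^2$ in $U$. The components of this vector along $\xi$ and $\tau$ are $\xi\cdot p-\sqrt m/\eps$ and $\tau\cdot p$. For any $0\le q\le C\gamma(p)$, Young's inequality and \eqref{PW1} give $\eps q^2\le C(\sqrt m\,q+f)$. We apply this to $q=\gamma(p)-\xi\cdot p$ and to $q=|\tau\cdot p|$. Then $\eps|p-\frac{\sqrt m}\eps\nabla n|^2\le C(f+|\partial_su|)$, and \eqref{MIS} follows.

Integration by parts, $\cN\le C\cE$ and Stokes' theorem show that
\begin{equation}\label{NULL}
 \int a\nabla\hat\kappa\cdot\nabla^\perp u=\int u\,\nabla a\cdot\nabla^\perp\hat\kappa
 =\int_{\partial P}\kappa\,a'\,ds+O(\cE)=\sum_i\Lambda_ib_i+O(\cE).
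\end{equation}
With \eqref{MIS} and Lemma~\ref{LEM:T}, this proves \eqref{F1}.

For \eqref{F2} we use \eqref{STRESS}. As $p=-2\nabla u-\nabla G$ and $\Div B=0$,
\[
 \int\mathsf T[B]=2\int a\nabla\mu\cdot\nabla^\perp u+\int G\,B\cdot\nabla\mu ,
\]
and the last integral is $O(\eps(1+\sqrt\cR))$. On the left,
\[
 \mathsf T[B]=-\eps\gamma_\eps(p)\,p\cdot(z\cdot\nabla)B=-\sqrt m\,p\cdot(z\cdot\nabla)B+O(|\dd|).
\]
We want to replace $z$ by $\Xi$. In $U$, put $y=z-\xi$ and expand $p$ and $y$ in the basis $\nu,\tau$. By \eqref{aB},
\[
 |p\cdot(y\cdot\nabla)B|\le C\big(|(p\cdot\nu)(y\cdot\nu)|+|\tau\cdot p|+|n||p|\big)
 \le C\big(|p\cdot y|+|\tau\cdot p|+|n||p|\big).
\]
Since $p\cdot y=\gamma_\eps(p)-\xi\cdot p$, the replacement causes an error of at most $C\cT$. The field $(\Xi\cdot\nabla)B$ is Lipschitz, so
\[
 \int\mathsf T[B]=c_0\int\nabla u\cdot(\Xi\cdot\nabla)B+O(\cT)
 =-c_0\int_{\partial P}\nu\cdot(\xi\cdot\nabla)B\,ds+O(\cT).
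\]
On $\Gamma_i$, the function $B\cdot\nu_i$ is constant and $\Div B=0$, whence $\nu\cdot(\xi\cdot\nabla)B=-\gamma_i(B\cdot\tau_i)'$. Applying \eqref{SBP} to $y_i=B(x_i)$, we obtain $\int\mathsf T[B]=c_0\sum_i\Lambda_ib_i+O(\cT)$. We subtract $c_0$ times \eqref{NULL} and get
\[
 \Big|\int a\nabla\omega\cdot\nabla^\perp u\Big|\le C\big(\cT+\eps\sqrt\cR\big).
\]
By \eqref{MIS}, the left-hand side of \eqref{F2} is therefore at most $C(\cT+\sqrt{\cR\cT})$, and Lemma~\ref{LEM:T} completes the proof.
\end{proof}

\subsection{Passing to the limit}

We now prove Theorem~\ref{THM}. Let $(\ph,J)$ be a dissipative weak solution, and put
\[
 \Delta(t)=\Big\|\frac{1+\ph(t)}2-\one_{\bar P(t)}\Big\|_{L^1(\Omega)} .
\]
This function is continuous, and $\Delta(0)\le\sqrt\sigma$.

\medskip\noindent\textbf{The fitted polygon.}
Let $\Phi_k(\ph,h)$ denote the left-hand side of \eqref{FIT}. Since $\int_{\Gamma_i}\zeta_k=\delta_{ik}$ and $\hat\zeta_k$ is Lipschitz in $(x,h)$,
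\begin{equation}\label{IFT}
 \big|\Phi(\ph,h')-\Phi(\ph,h)+(h'-h)\big|\le C\Big(|h'-h|+\Big\|\frac{1+\ph}2-\one_{P(h)}\Big\|_{L^1}\Big)|h'-h| .
\end{equation}
Hence, as long as $\Delta(t)$ is below a small constant, the map $h\mapsto h+\Phi(\ph(t),h)$ is a contraction of a ball of fixed radius around $\bar h(t)$. Its fixed point $h(t)\in\mathcal K$ is fitted to $\ph(t)$ and satisfies $|h(t)-\bar h(t)|\le C\Delta(t)$. By \eqref{IFT}, $|h(t')-h(t)|\le C\|\ph(t')-\ph(t)\|_{H^1(\Omega)^*}$ for nearby times, so $h$ is absolutely continuous. From now on, all quantities refer to $\ph(t)$ and $P(h(t))$. Define the absolutely continuous function
\[
 \tilde\jmath(t)=E_\eps(\ph_0)-\int_0^t\cD-c_0\cP(h(t)).
\]
By \eqref{EI} and \eqref{INI}, $j\le\tilde\jmath$ and $\tilde\jmath(0)\le C\sqrt\sigma$. Fix a small $\delta_1>0$, and let $T_1\le T$ be the largest time up to which $\Delta\le\delta_1$ and $\tilde\jmath\le\delta_1$. On $[0,T_1]$, Lemma~\ref{LEM:COER} applies and gives
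\[
 \cN\le C\cE,\qquad \cE\le2(\tilde\jmath+\sqrt\sigma)\le1 .
\]
Passing to the limit in the difference quotients of $\Phi(\ph(t),h(t))=0$, and using \eqref{IFT}, \eqref{WF} and \eqref{FLUX}, we find for a.e.\ $t\le T_1$
\[
 \dot h_k=-\frac1{2\eps}\int m\nabla\mu\cdot\nabla\hat\zeta_k+O(\cE|\dot h|).
\]
In particular, $|\dot h|\le C(1+\sqrt\cR)$ if $\delta_1$ and $\sigma$ are small, and so
\begin{equation}\label{HDOT}
 \dot h_k=-\frac1{2\eps}\int m\nabla\mu\cdot\nabla\hat\zeta_k+O\big(\cE(1+\sqrt\cR)\big).
\end{equation}

\medskip\noindent\textbf{The relative energy inequality.}
We recall that $\cP(h)=\sum_k\Lambda_kh_k$ and $\hat\kappa=\sum_k\Lambda_k\hat\zeta_k$. Thus \eqref{HDOT} gives
\begin{align*}
 \frac{d\tilde\jmath}{dt}
 &=-\frac1\eps\int m\nabla\mu\cdot\nabla\omega+O\big(\cE(1+\sqrt\cR)\big)\\
 &=-\cR-\frac{c_0}{2\eps}\int m\nabla\omega\cdot\nabla\hat\kappa+O\big(\cE(1+\sqrt\cR)\big).
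\end{align*}
By \eqref{F2} and Young's inequality,
\[
 \frac{d\tilde\jmath}{dt}+\frac12\cR\le C\cE\le C(\tilde\jmath+\sqrt\sigma).
\]
Gronwall's lemma yields
\begin{equation}\label{GRON}
 \sup_{[0,T_1]}\big(\tilde\jmath+\sqrt\sigma+\cE\big)+\int_0^{T_1}\cR\le C\sqrt\sigma .
\end{equation}

\medskip\noindent\textbf{The motion of the facets.}
We insert $\mu=\frac{c_0}2\hat\kappa+\omega$ into \eqref{HDOT}. Since $c_0^2/4=\pi^2/16$, Proposition~\ref{PROP:FLUX} shows that
\[
 |\dot h-V(h)|\le C\big(\sqrt{\cE+\cR}+\cR\big).
\]
By \eqref{GRON}, the time integral of the right-hand side is at most $C\sigma^{1/4}$. As $V$ is Lipschitz and $|h(0)-\bar h(0)|\le C\sqrt\sigma$, a second application of Gronwall's lemma gives $|h-\bar h|\le C\sigma^{1/4}$ on $[0,T_1]$. Hence
\[
 \Delta\le\cN+C\eps+C|h-\bar h|\le C\sigma^{1/4},\qquad
 \big|E_\eps(\ph)-c_0\cP(\bar h)\big|\le|j|+C|h-\bar h|\le C\sigma^{1/4}.
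\]
If $\sigma_0$ is small, then $\Delta$ and $\tilde\jmath$ stay below $\delta_1/2$ on $[0,T_1]$. Therefore $T_1=T$, and Theorem~\ref{THM} is proved.\qed

\section*{Appendix: Integration by parts and the energy inequality}
\renewcommand\thesection{A}
\setcounter{theorem}{0}
\setcounter{equation}{0}

The first inequality below is well known, cf.\ \cite{LV}.

\begin{lemma}\label{LEM:IBP}
Let $\ph\in H^2(\Omega)$ with $|\ph|\le1$. Then
\[
 \int_O\frac{|\nabla\ph|^4}{m^2}\le C\int|D^2\ph|^2
\]
with an absolute constant $C$. If $Z\in L^q_{\rm loc}(O;\R^2)$ for some $q>1$, and if $\Div Z$ and $Z\cdot\nabla\ph/m$ belong to $L^1(O)$, then $\int_O\Div Z=0$.
\end{lemma}

\begin{proof}
For $g=1\pm\ph+\lambda$ with $\lambda>0$, integration by parts gives
\[
 \int\frac{|\nabla g|^4}{g^2}=\int\frac{\Div(|\nabla g|^2\nabla g)}g\le C\int\frac{|\nabla g|^2}g\,|D^2g| .
\]
We apply the Cauchy--Schwarz inequality, let $\lambda\to0$, and use $2/m=(1-\ph)^{-1}+(1+\ph)^{-1}$.

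For the second claim, let $\eta_k=\min\{1,(km-1)^+\}$. This function has compact support in $O$ and belongs to $W^{1,q'}$ for all $q'<\infty$. Moreover, $|Z\cdot\nabla\eta_k|\le4|Z\cdot\nabla\ph|\,m^{-1}\one_{\{0<m\le2/k\}}$. We let $k\to\infty$ in $\int\eta_k\Div Z=-\int Z\cdot\nabla\eta_k$.
\end{proof}

In Section~4 the lemma is applied to $\mu\nabla\ph$, to $\chi m(Y\cdot\nabla)\Upsilon$, to the stress tensor applied to $\chi B$, to $G\chi\mu B$ and $G\mu B$, and to multiples of $\nabla^\perp u$. With $v=\arcsin\ph$, its hypotheses follow in each case from $\mu\in L^2$, $\sqrt m\,\nabla\mu\in L^2$, $\nabla v\in L^4$, $\sqrt m\,D^2v\in L^2$, \eqref{Gm} and $e\le C_\eps m(1+|\nabla v|^2)$.

\begin{lemma}\label{LEM:EI}
Assume \ref{A1}--\ref{A3}, and let $\ph_0\in H^1(\Omega)$ with $|\ph_0|\le1$. Then \eqref{Sys} has a dissipative weak solution.
\end{lemma}

\begin{proof}
We apply \cite[Theorem~3.1]{GKS} with anisotropy $\eps A_\eps$, mobility $b(y)=(1-y^2)/\eps$ and potential $(1-y^2)/(2\eps)$. The entropy condition imposed there on $\ph_0$ holds automatically for this mobility. The theorem provides a weak solution as a limit of solutions $(\ph_l,J_l)$ of problems with positive mobilities $b_l$, a potential with bounded second derivative, and data $\ph_{0,l}=(1-\delta_l)\ph_0$, where $\delta_l\to0$. It is shown in \cite[Section~4]{GKS} that $\ph_l\to\ph$ in $C^0([0,T];L^2(\Omega))$, that $J_l\rightharpoonup J$ in $L^2$, and that $b_l(\ph_l)\to b(\ph)$ boundedly a.e. Moreover, the energy $E$ of the approximate problems satisfies $E(\ph_l(s))\le E(\ph_{0,l})$ for a.e.\ $s$.

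The approximate chemical potentials lie in $L^2(0,T;H^1(\Omega))$, and $\partial_t\ph_l\in L^2(0,T;H^1(\Omega)^*)$. Since $E$ is convex up to a multiple of $\|\cdot\|_{L^2}^2$, the chain rule for convex functionals gives, for a.e.\ $s<t$,
\[
 E(\ph_l(t))+\int_s^t\!\!\int\frac{|J_l|^2}{b_l(\ph_l)}=E(\ph_l(s))\le E(\ph_{0,l}).
\]
We let $s\to0$ and then $l\to\infty$. The function $(J,b)\mapsto|J|^2/b$ is convex and lower semicontinuous, so \eqref{EI} follows for a.e.\ $t$. It holds for all $t$ because $\ph$ is weakly continuous with values in $H^1(\Omega)$.
\end{proof}

\end{document}
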